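# First-order rigidity of all higher-rank lattices, and arithmetic in uniform lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible higher-rank lattice in characteristic zero is determined, among finitely generated groups, by its first-order theory. This answers a question of Avni, Lubotzky and Meiri, who treated the non-uniform case. We also prove that a centerless uniform higher-rank lattice is bi-interpretable with the ring $\mathbb Z$, provided one factor of the ambient group lies outside an explicit list. Neither proof uses the congruence subgroup property.

## 1. Introduction

Bunina, Myasnikov and Plotkin [BMP] recover a ring $R$ inside a Chevalley group $G(R)$ from the double centralizers of root elements. Related results are due to Segal and Tent [ST] and, for isotropic groups, to Voronetsky [V]. These arguments rest on unipotent elements. We ask whether a group still sees its arithmetic when it has no unipotents.

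A *higher-rank lattice* is an irreducible lattice in a finite product $\prod_i\mathbf G_i(F_i)$. Here the $F_i$ are local fields of characteristic zero, the $\mathbf G_i$ are connected, absolutely almost simple and isotropic, and $\sum_i\operatorname{rk}_{F_i}\mathbf G_i\ge2$. A finitely generated group is *first-order rigid* if every finitely generated group elementarily equivalent to it is isomorphic to it. Definability and interpretations allow parameters.

**Previous results.**

- Avni, Lubotzky and Meiri [ALM] proved that groups abstractly commensurable with *non-uniform* higher-rank lattices are first-order rigid. They speculated that uniform lattices are too.
- Avni and Meiri [AM1] proved bi-interpretability with $\mathbb Z$ for centerless higher-rank congruence lattices that are either non-uniform, or of orthogonal type in dimension at least $9$ with Witt index at least $2$ at some place. They conjectured it for all higher-rank lattices. Further orthogonal cases hold under GRH [AM2].

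These works use ideas from the congruence subgroup problem, which is open even for norm-one groups of quaternion division algebras [Ra]. In rank one, torsion-free uniform lattices in Lie groups are not first-order rigid [Sel].

**Theorem A.** *Every group abstractly commensurable with a higher-rank lattice is first-order rigid.*

Call a factor $\mathbf G_i(F_i)$ *exceptional* if each of its maximal $F_i$-tori contains a maximal $F_i$-split torus. No $p$-adic factor is exceptional. The exceptional factors are the complex groups and the real groups with Lie algebra $\mathfrak{so}(2n+1,1)$, $\mathfrak{sl}_n(\mathbb H)$ or $\mathfrak e_{6(-26)}$.

**Theorem B.** *Let $\Gamma$ be a uniform higher-rank lattice in a group with at least one non-exceptional factor. Then $\Gamma/Z(\Gamma)$ is bi-interpretable with the ring $\mathbb Z$.*

It follows, as in [AM1], that the theory of $\Gamma$ is undecidable and that all finitely generated subgroups of $\Gamma/Z(\Gamma)$ are definable. By [Kh], a single sentence characterizes $\Gamma/Z(\Gamma)$ among finitely generated groups.

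Theorem B covers all uniform lattices in $\mathrm{SL}_n(\mathbb R)$ and $\mathrm{SL}_n(\mathbb Q_p)$ for $n\ge3$. It also covers all irreducible uniform lattices in $\mathrm{SL}_2(\mathbb R)^2$ and $\mathrm{SL}_2(\mathbb Q_p)\times\mathrm{SL}_2(\mathbb Q_q)$. We do not settle bi-interpretability when all factors are exceptional or when the center is retained. Our formulas are not existential, so they do not settle the Diophantine problem for uniform lattices.

**Method.** Both proofs use the rank of the double centralizer of a semisimple element. Ranks of centralizers as invariants of lattices go back to Prasad and Raghunathan [PRag]. For Theorem A, we show with Néron's specialization theorem that this rank would be too small in a proper finitely generated elementary extension. For Theorem B, we show that its variation defines a real or $p$-adic topology, from which the number field can be recovered.

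## 2. Double centralizers

By [ALM] we need only consider uniform lattices. By Margulis's arithmeticity theorem [M, Ch. IX], such a lattice modulo its center has the following form.

- $K$ is a number field, and $\mathbf G$ is an adjoint, absolutely simple, anisotropic $K$-group, viewed as a matrix group through $\operatorname{Ad}$.
- $S$ is a finite set of places at which $\mathbf G$ is isotropic, containing all archimedean such places, and $r=\sum_{w\in S}\operatorname{rk}_{K_w}\mathbf G\ge2$.
- $\Gamma\le\mathbf G(K)$ is $S$-arithmetic.

We use standard facts from [M] and [PlR]. The group $\Gamma$ is finitely generated, virtually torsion-free and Zariski dense, and its elements are semisimple. For a $K$-torus $\mathbf T\le\mathbf G$, the group $\Gamma\cap\mathbf T(K)$ is finitely generated and cocompact in $\prod_{w\in S}\mathbf T(K_w)$, and
$$\operatorname{rank}(\Gamma\cap\mathbf T(K))=\sum_{w\in S}\operatorname{rk}_{K_w}\mathbf T.\tag{1}$$
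Let $\mathbf H$ be the simply connected cover of $\mathbf G$. The image $G^+$ of $\prod_{w\in S}\mathbf H(K_w)$ is open and of finite index in $\prod_{w\in S}\mathbf G(K_w)$.

For each $w\in S$ choose a maximal $K_w$-split torus $\mathbf S_w$ and simple relative roots. Let $\Pi$ be the set of all these roots, so $|\Pi|=r$. For $\beta\in\Pi$, let $v_\beta$ span the top exterior power of the nilradical of the corresponding maximal parabolic subalgebra. It generates an absolutely irreducible representation $V_\beta$ over $K_w$. Its highest relative weight space is the line through $v_\beta$. Every other weight is obtained from the highest by subtracting simple roots, among them $\beta$. Let $v_\beta^*$ be the corresponding coordinate functional.

We view group elements as points of the compact space
$$\mathbb P=\prod_{\beta\in\Pi}\mathbb P(\operatorname{End}V_\beta).$$
Multiplication on $\mathbb P$ is continuous wherever the products are nonzero. An endomorphism is *proximal* if it has a unique eigenvalue of largest absolute value and this eigenvalue is simple. A point of $\mathbb P$ is proximal if all its coordinates are. These are open conditions.

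Our basic set is
$$X=\{\gamma\in\Gamma:\ Z(C_\Gamma(\gamma))\text{ has rank }r\}.$$

**Lemma 1.** *The set $X$ is definable and contains every proximal element of $\Gamma$. Each $\gamma\in X$ centralizes a maximal $K_w$-split torus for every $w\in S$.*

*Proof.* Put $B=Z(C_\Gamma(\gamma))$. The identity component of its Zariski closure is a $K$-torus centralizing $\gamma$. By (1), $B$ is finitely generated of rank at most $r$, and equality forces this torus to contain a maximal split torus at each $w$. If $\ell$ is a prime such that $\Gamma$ has no $\ell$-torsion, then $X$ is defined by $|B/B^\ell|=\ell^r$.

Suppose $\gamma$ is proximal. Its Jordan projection at $w$ then lies in the open Weyl chamber [B]. So, after conjugation in $\mathbf G(K_w)$, it centralizes $\mathbf S_w$, expands the positive root spaces and contracts the negative ones. Its centralizer preserves the expanded and contracted subalgebras, and hence centralizes $\mathbf S_w$. Thus the $K$-torus $Z(C_{\mathbf G}(\gamma))^\circ$ contains a maximal split torus at each $w$, and (1) gives $\gamma\in X$. ∎

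**Lemma 2.** *Suppose that $s\in G^+$ generates an unbounded subgroup and $s^n\to\varepsilon$ in $\mathbb P$. Then $x\varepsilon y$ is in the closure of $\Gamma$ for all $x,y\in G^+$.*

*Proof.* By strong approximation and the Howe–Moore theorem [HM], $s$ is mixing on $G^+/(\Gamma\cap G^+)$. So for any neighborhoods $O_x$ of $x$ and $O_y$ of $y$, the set $O_xs^nO_y$ meets $\Gamma$ for all large $n$. ∎

For $\xi\in\mathbb P$, the map $\xi_\beta x(v_\beta\otimes v_\beta^*)y$ is proximal exactly when
$$v_\beta^*(y\xi_\beta xv_\beta)\ne0.\tag{2}$$
By irreducibility, (2) holds on an open dense subset of $G^+\times G^+$. This gives a form of a lemma of Abels, Margulis and Soifer [AMS].

**Lemma 3.** *There are $f_1,\dots,f_n\in\Gamma$ such that every $g\in\Gamma$ satisfies $gf_i\in X$ for some $i$.*

*Proof.* Take $s\in G^+\cap\prod_w\mathbf S_w(K_w)$ with $|\beta(s)|>1$ for all $\beta$. Then $s^n\to(v_\beta\otimes v_\beta^*)_\beta$. By Lemma 2 and (2), for every $\xi\in\mathbb P$ there is $f\in\Gamma$ with $\xi f$ proximal. Now apply compactness of $\mathbb P$ and Lemma 1. ∎

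## 3. Proof of Theorem A

An element of $\mathbf G$ is *strongly regular* if its centralizer is a maximal torus. These elements form a dense open subset $\mathbf G^{sr}$.

**Proposition 4.** *Let $E\supset K$ be a field, and let $\Lambda\le\mathbf G(E)$ be a finitely generated group containing $\Gamma$. Suppose that each of $a_1,\dots,a_n\in\Lambda$ has an entry transcendental over $K$. Then there is $\gamma\in\Gamma$ such that every $a_i\gamma$ is strongly regular and every $C_\Lambda(a_i\gamma)$ has rank at most one.*

*Proof.* Let $\Gamma'$ be the preimage of $\Gamma$ in $\mathbf H(K)$. By strong approximation, it is dense in $\prod_{\mathfrak p\notin S_0}\mathbf H(\mathcal O_{\mathfrak p})$ for some finite set of primes $S_0$. Call a subset of $\Gamma'$ *ample* if, for every finite $S_1\supset S_0$, it contains the preimage of a nonempty open subset of $\prod_{\mathfrak p\notin S_1}\mathbf H(\mathcal O_{\mathfrak p})$.

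Ample sets are nonempty. They are closed under finite intersections, because the conditions can be imposed at disjoint finite sets of primes. So it suffices to show, for one element $a=a_i$, that the suitable $\gamma$ form an ample set.

We use Cassels's theorem [C]: a finitely generated domain of characteristic zero embeds in $\mathbb Z_p$ for infinitely many $p$.

**Step 1: if $k\supset K$ is finitely generated, the elements of $\Gamma'$ outside a thin subset of $\mathbf H(k)$ form an ample set.** Thin sets are meant in the sense of [Ser, §9]. The assertion is clear for a proper closed subset. It remains to treat the image of $Y(k)$, where $Y$ is a geometrically irreducible finite étale cover, of degree at least two, of an open set $U\subset\mathbf H_k$.

Enlarge $k$ so that the Galois closure is geometrically irreducible. By Jordan's theorem, some element of its Galois group fixes no sheet of $Y$. Spread the cover out over a finitely generated ring, and embed that ring in $\mathbb Z_p$ with $p$ large. By the Chebotarev theorem over finite fields, the chosen element is a Frobenius at some point of $U(\mathbb F_p)$. No lift of this point to $\mathbf H(\mathbb Z_p)$ lies in the image of $Y(\mathbb Q_p)$.

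**Step 2: the cover that splits the centralizers.** We may assume that $E$ is finitely generated and contains a number field splitting $\mathbf G$. Let $\mathbf T$ be a split maximal torus, $Q$ its character group and $W$ the Weyl group. Since $\mathbf G$ is adjoint, $Q$ is the root lattice.

The conjugation map $\mathbf G/\mathbf T\times\mathbf T^{sr}\to\mathbf G^{sr}$ is a $W$-torsor. If its fiber over $h\in\mathbf G^{sr}(E)$ is the spectrum of a field $E_h$, then
$$C_{\mathbf G}(h)(E)=\operatorname{Hom}_W(Q,E_h^\times).\tag{3}$$
Under this identification, the values of an element on the roots are eigenvalues of its adjoint action.

Pull the torsor back along $\mathbf H_E\to\mathbf G_E$, $g\mapsto ag$, and let $\widetilde H$ be the normalization of $\mathbf H_E$ in the resulting cover. Over $\overline E$, translate by a lift of $a$ to $\mathbf H$. The cover then becomes an open part of the Grothendieck–Springer map $\mathbf H\times^{\mathbf B}\mathbf B\to\mathbf H$, where $\mathbf B$ is a Borel subgroup. So $\widetilde H$ is geometrically irreducible, and the smooth variety $\mathbf H\times^{\mathbf B}\mathbf B$ maps birationally to $\widetilde H_{\overline E}$.

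By Rosenlicht's theorem, an invertible function on $\mathbf H\times\mathbf B$ is a constant times a character of $\mathbf B$. Hence $\mathcal O(\widetilde H)^\times/E^\times$ embeds $W$-equivariantly in the weight lattice. The reflection representation of $W$ is nontrivial and absolutely irreducible, so
$$\operatorname{Hom}_W(Q,\mathcal O(\widetilde H)^\times)\text{ has rank at most one.}\tag{4}$$

**Step 3: a curve.** Choose a field $K\subset k\subset E$, algebraically closed in $E$, with $\operatorname{trdeg}(E/k)=1$ and $a\notin\mathbf G(k)$. Write $E=k(C)$ with $C$ a smooth projective curve. Put $k'=k(\mathbf H)$. Then $E(\widetilde H)$ is the function field of a smooth projective curve $\widetilde C$ over $k'$, which is a $W$-cover of $C_{k'}$.

We claim that $\widetilde C$ is geometrically connected. Otherwise $E(\widetilde H)$ contains a nontrivial finite extension of $k'$. Since $k$ is algebraically closed in $E(\widetilde H)$, this extension defines a geometrically irreducible cover of $\mathbf H_k$. The variety $\mathbf H_{\overline k}$ is simply connected, so by purity the cover ramifies along a divisor. Then $\widetilde H$ ramifies along that divisor too.

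Consequently there is an irreducible divisor $D_0\subset\mathbf G_{\overline k}$ such that $D_1=aD_0$ is a component of $\mathbf G\setminus\mathbf G^{sr}$. The divisor $D_1$ is defined over $\overline k$ and is conjugation invariant. Its stabilizer under left translation is a proper normal subgroup, hence trivial. So $a$ is the unique solution of $aD_0=D_1$. This forces $a\in\mathbf G(\overline k)$, a contradiction.

**Step 4: specialization.** Let $R\subset E$ be the finitely generated ring generated by the entries of $\Lambda$. Choose a finite set $\Sigma\subset C$ outside which all elements of $R$ are regular, and let $\widetilde\Sigma$ be its reduced preimage in $\widetilde C$.

Spread $\widetilde C$ out over an open set $U\subset\mathbf H_k$ to a smooth projective family of geometrically connected curves with $W$-action, in which $\widetilde\Sigma$ is finite étale. After shrinking $U$, each $\gamma\in U(k)$ has $a\gamma\in\mathbf G^{sr}$ and $k(\widetilde C_\gamma)=E_{a\gamma}$.

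Let $\mathcal U$ be the group of nonzero functions on $\widetilde C$ with divisor supported on $\widetilde\Sigma$. Define $\mathcal U_\gamma$ likewise on $\widetilde C_\gamma$, and put
$$\mathcal Y=\operatorname{Hom}_W(Q,\mathcal U),\qquad \mathcal Y_\gamma=\operatorname{Hom}_W(Q,\mathcal U_\gamma).$$
Eigenvalues of elements of $\Lambda$ are units in the integral closure of $R$. So (3) gives $C_\Lambda(a\gamma)\subset\mathcal Y_\gamma$.

The group $\mathcal U/k'^\times$ is a finitely generated group of divisors. The map $\mathcal Y\to\operatorname{Hom}_W(Q,\mathcal U/k'^\times)$ has finite kernel, and its cokernel is killed by $|W|$, as one sees by lifting and averaging. The same holds for $\mathcal Y_\gamma$. In particular, $\mathcal Y$ is finitely generated. After shrinking $U$ again, we obtain specialization maps $\mathcal Y\to\mathcal Y_\gamma$ compatible with divisors.

Outside a thin set of $\gamma$, two things hold:

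- each closed point of $\widetilde\Sigma$ specializes to a single closed point;
- specialization is injective on $J=\operatorname{Jac}(\widetilde C)(k')$.

The second is Néron's theorem [N], [Ser, §11.1], whose proof applies to our base $U$. Indeed, $J$ is finitely generated and specialization is injective on its torsion. Outside a thin set, specialization is also injective modulo $2$ and bijective on $2$-torsion. Its kernel is then torsion-free and $2$-divisible, hence zero.

For such $\gamma$, specialization identifies the principal divisors supported on $\widetilde\Sigma$ with those supported on $\widetilde\Sigma_\gamma$. Therefore
$$\mathcal Y\to\mathcal Y_\gamma\text{ has finite cokernel.}\tag{5}$$
By Step 1, (5) holds on an ample set.

**Step 5: integrality.** Let $\phi_1,\dots,\phi_m$ generate the group $\mathcal F\subset E(\widetilde H)^\times$ generated by all values of elements of $\mathcal Y$. Let $Z$ be one of the finitely many prime divisors of $\widetilde H$ occurring in their divisors. Choose $z\in Z(\overline E)$ that is smooth on $\widetilde H$ and lies on none of the others. Write $\phi_j=\varpi^{n_j}\phi_j'$, where $\varpi$ is a local equation of $Z$ and $\phi_j'$ is invertible at $z$.

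For arbitrarily large $p$, we can embed $E(z)$ in $\mathbb Q_p$ so that $R\subset\mathbb Z_p$, the image $z_0$ of $z$ lies in $\mathbf H(\mathbb Z_p)$, and all $\phi_j'(z)$ are units. The map $\widetilde H\to\mathbf H_E$ is a finite Galois quotient. So every $\gamma\in\Gamma'\cap U(k)$ close enough to $z_0$ has a lift $\widetilde\gamma\in\widetilde H(\overline{\mathbb Q}_p)$ close to $z$. Then $0<|\varpi(\widetilde\gamma)|<1$, and
$$|\phi(\widetilde\gamma)|=|\varpi(\widetilde\gamma)|^{\operatorname{ord}_Z\phi}\qquad(\phi\in\mathcal F).$$

Doing this for each $Z$ gives an ample set of $\gamma$ with the following property. If $\phi\in\mathcal F$ specializes at $\gamma$ to a unit in the integral closure of $R$, then $\phi$ has trivial divisor, and so $\phi\in\mathcal O(\widetilde H)^\times$.

Take $\gamma$ in this set satisfying (5). Every element of $C_\Lambda(a\gamma)$ has a positive power that is the specialization of an element of $\mathcal Y$. By the property just proved, that element belongs to the group in (4). So $C_\Lambda(a\gamma)$ has rank at most one. ∎

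*Proof of Theorem A.* Let $\Phi$ be abstractly commensurable with a uniform higher-rank lattice. It has a torsion-free normal subgroup $\Gamma$ of finite index $m$ that is of the form in §2. Let $\Psi\equiv\Phi$ be finitely generated.

By [ALM, §5], every group abstractly commensurable with a higher-rank lattice embeds elementarily in every model of its theory. So we may assume $\Phi\prec\Psi\prec\Phi^*$, where $*$ denotes a nonprincipal ultrapower over $\mathbb N$. The group $\Lambda=\Psi\cap\Gamma^*\le\mathbf G(K^*)$ is finitely generated and torsion-free, and $\Psi=\Phi\Lambda$. It suffices to prove $\Lambda=\Gamma$.

Suppose $a\in\Lambda\setminus\Gamma$. Since $K$ is algebraically closed in $K^*$ and $\Gamma^*\cap\mathbf G(K)=\Gamma$, some entry of $a$ is transcendental. Apply Proposition 4 to the elements $f_ia$, with $f_i$ as in Lemma 3, to obtain $\gamma$. By Lemma 3 and Łoś's theorem, some $x=a\gamma f_i$ lies in $X^*$. This element is conjugate in $\Lambda$ to $f_ia\gamma$. So it is strongly regular, and $C_\Lambda(x)$ has rank at most one.

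Fix a prime $\ell\nmid m$. The group $C=C_{\Gamma^*}(x)$ is abelian, so $x\in X^*$ gives $|C/C^\ell|=\ell^r\ge\ell^2$. Every $\ell$-th root in $\Phi^*$ of an element of $\Gamma^*$ lies in $\Gamma^*$. Hence $\Phi^*$ satisfies the following first-order statement:

> There are $y,z$ commuting with $x$ such that no $y^{mi}z^{mj}$, with $0\le i,j<\ell$ and $(i,j)\ne(0,0)$, is the $\ell$-th power of an element commuting with $x$.

The statement then holds in $\Psi$. So $y^m,z^m\in C_\Lambda(x)$ are independent modulo $\ell$-th powers. This is impossible in a torsion-free abelian group of rank at most one. ∎

## 4. Defining a topology

Let $\Gamma$ be as in §2, and suppose that the factor at $w_0\in S$ is not exceptional. Put $F=K_{w_0}$ and $\mathbf S=\mathbf S_{w_0}$.

### 4.1. A rank-one group in the closure of $\Gamma$

For a simple root $\alpha$ at $w_0$, let $\mathbf S_\alpha=(\ker\alpha)^\circ$ and $\mathbf M=C_{\mathbf G}(\mathbf S_\alpha)$. Write $V_\alpha=V_0\oplus V_1$, where $V_0$ is the $\mathbf S_\alpha$-weight space containing $v_+=v_\alpha$ and $V_1$ is the sum of the others. Let $e$ be the projection onto $V_0$.

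The $\mathbf M$-module $V_0$ is absolutely irreducible. The image $\mathbf L$ of $\mathbf M$ in $\mathrm{PGL}(V_0)$ is the unique isotropic $F$-simple factor of the adjoint group of $\mathbf M$, and it has $F$-rank one.

We can choose $\alpha$ so that *$\mathbf L$ is absolutely simple and has an anisotropic maximal torus*, as follows.

- If $F$ is $p$-adic, anisotropic maximal tori always exist [PlR, Theorem 6.21]. Choose $\alpha$ so that $\alpha$ or $2\alpha$ is conjugate to the highest relative root. That root space is absolutely irreducible under $C_{\mathbf G}(\mathbf S)$, so $\mathbf L$ has only one geometric factor.
- If $F=\mathbb R$, a maximally split maximal torus is not maximally compact, so it has a real root [Kn, Proposition 6.70]. Its restriction to $\mathbf S$ is conjugate to $\alpha$ or $2\alpha$ for some simple $\alpha$. The Cayley transform gives a compact maximal torus of $\mathbf L$, which is therefore absolutely simple.

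If $\operatorname{rk}_F\mathbf G=1$, then $e=1$ and we put $A=\{1\}$. Otherwise we use [PRap]: there is a maximal $K$-torus with no proper nontrivial $K$-subtorus in any prescribed conjugacy class over $F$. After conjugating $\mathbf S$, we obtain such a torus $\mathbf T\subset\mathbf M$ whose maximal $F$-split subtorus is $\mathbf S_\alpha$. Put $A=\Gamma\cap\mathbf T(K)$. This group is infinite by (1). It is the centralizer of any of its elements of infinite order, so it is definable.

Let $F_0$ be the algebraic closure of $K$ in $F$. The groups $\mathbf S_\alpha$ and $\mathbf M$ are defined over $F_0$. After conjugating in $\mathbf M(F)$, we may assume that $\mathbf S$, $V_\alpha$, $e$ and $\mathbf L$ are too.

Unless stated otherwise, limits are now taken in $\mathbb P(\operatorname{End}V_\alpha)$. We identify $\operatorname{End}V_0$ with $e(\operatorname{End}V_\alpha)e$, so that $e$ is the identity of $\mathbf L$. Define
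$$\pi(g)=ege\quad\text{whenever }ege\text{ is invertible on }V_0.$$
Let $\mathbf N^\pm$ be the unipotent radicals of the standard and opposite parabolics with Levi subgroup $\mathbf M$. On the big cell $\mathbf N^-\mathbf M\mathbf N^+$ we have $\pi(n^-mn^+)=\pi(m)$. So $\pi$ takes values in $\mathbf L$. Likewise, if $\xi$ is in the closure of $\mathbf G(F)$ and $e\xi e\ne0$, then $e\xi e$ is in the closure of $\mathbf L(F)$. Let $\Gamma^\circ$ be the set of elements of $\Gamma$ at which $\pi$ is defined.

Suppose $e\ne1$. The closure $\overline A$ of $\pi(A)$ in $\mathbf L(F)$ is a compact group. For $t\in A$, let $\delta(t)$ be its spectral radius on $V_1$ divided by the common absolute value of its eigenvalues on $V_0$. The function $\delta$ is submultiplicative, and for $\tau\in\overline A$,
$$t_n\to\tau\iff\delta(t_n)\to0\text{ and }\pi(t_n)\to\tau.$$
Since $A$ is cocompact in $\prod_w\mathbf T(K_w)$, some $t\in A$ has $\delta(t)<1$. Its powers accumulate at $e$.

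Choose $s\in G^+\cap\prod_w\mathbf S_w(K_w)$ with $s_{w_0}\in\mathbf S_\alpha(F)$ and $|\beta(s)|>1$ for all $\beta\ne\alpha$. **Because $r\ge2$**, it generates an unbounded subgroup. So Lemma 2 applies, with
$$\varepsilon_\alpha=e,\qquad\varepsilon_\beta=v_\beta\otimes v_\beta^*\quad(\beta\ne\alpha).$$

Let $L$ be the intersection of $\mathbf L(F)$ with the closure of $\Gamma$. It is closed under multiplication. By Lemma 2, it contains the open finite-index normal subgroup $L^+$ generated by unipotents. So $L$ is an open subgroup of finite index in $\mathbf L(F)$. For $g\in\Gamma^\circ$ we have $tgt\to\pi(g)$ as $t\to e$ in $A$. Also, $g_n\to l\in L$ implies $\pi(g_n)\to l$. Thus
$$\pi(\Gamma^\circ)\text{ is a dense subset of }L.$$

### 4.2. Definable neighborhoods of $e$

The orbit $\mathcal B=\mathbf L(F)[v_+]$ is the compact space of proper $F$-parabolics of $\mathbf L$. We have
$$\mathbf G(F)[v_+]\cap\mathbb P(V_0)=\mathcal B.\tag{6}$$
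Indeed, by the Bruhat decomposition, a point on the left is $[nwv_+]$, with $n$ in the positive unipotent subgroup and $w$ in the relative Weyl group. The vector $nwv_+$ is $wv_+$ plus higher weight vectors, so $wv_+\in V_0$. The only extremal weights in $V_0$ are the highest weight and its reflection in $\alpha$. Hence $[wv_+]\in\mathcal B$, and $n$ preserves $\mathcal B$.

Call an element of $\mathbf L(F)$ *elliptic* if it fixes no point of $\mathcal B$. This condition is open and conjugation invariant. Regular elements of an anisotropic maximal torus are elliptic, so $L^+$ contains an elliptic element $l_0$.

**Lemma 5.** *If $k\in\Gamma^\circ$ and $\pi(k)$ is elliptic, then $gk\notin X$ for all $g\in\Gamma$ sufficiently close to $e$.*

*Proof.* An element of $C_{\mathbf G}(\mathbf S)(F)$ has a power that is the product of an element of $\mathbf S(F)$ and a bounded element. So it attains its spectral radius on an extremal weight line. By Lemma 1, every element of $X$ therefore attains its spectral radius on an eigenline in the compact set $\mathbf G(F)[v_+]$.

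If $ek$ were a limit of elements of $X$, it would have the same property. Its spectral radius is positive, so this eigenline would lie in $V_0$. By (6), $\pi(k)$ would fix a point of $\mathcal B$. ∎

Let $v_-$ be a lowest weight vector of $V_0$, and let $v_\pm^*$ be the coordinate functionals of $v_\pm$. Fix $b\in L^+\cap\pi(\mathbf S(F))$ with $b^{\pm n}\to v_\pm\otimes v_\pm^*$.

**Lemma 6.** *If $\eta\ne e$ lies in the closure of $\mathbf L(F)$, then $\eta l$ is proximal for some elliptic $l\in L^+$.*

*Proof.* By the rank-one Bruhat decomposition, the only zero of $v_\pm^*$ on $\mathcal B$ is $[v_\mp]$. Hence $v_+^*(l_0v_-)\ne0$, and $b^nl_0b^{-n}\to v_+\otimes v_-^*$.

By the Cartan decomposition, either $\eta$ has rank one, or it is a nontrivial element of $\mathbf L(F)$ and so moves a point of $L^+[v_+]$. In both cases $v_-^*(h^{-1}\eta hv_+)\ne0$ for some $h\in L^+$. Then $\eta h(v_+\otimes v_-^*)h^{-1}$ is proximal. Take $l=hb^nl_0b^{-n}h^{-1}$ with $n$ large. ∎

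**Lemma 7.** *Let $\xi\in\mathbb P$ lie in the closure of $\Gamma$, with $\xi_\alpha\ne e$. There is $k\in\Gamma^\circ$ such that $\pi(k)$ is elliptic and $\xi k$ is proximal.*

*Proof.* Choose a matrix representing $\xi_\alpha$. For $x,y\in\mathbf G$, put
$$\eta(x,y)=ey\xi_\alpha xe,\qquad\zeta(x,y)=(eye)(exe).$$
We first show that these matrices are linearly independent for some $(x,y)$.

Work over $\overline F$, with opposite Borel subgroups $\mathbf B^\pm$ compatible with our simple roots. Each absolute simple reflection either belongs to $\mathbf M$ or fixes $[v_+]$. So $eye\ne0$ on every cell $\mathbf B^-w\mathbf B^+$ of codimension at most one. Now $\zeta$ can vanish only where one of its factors vanishes or both are singular. Its zero set therefore has codimension at least two.

If $\eta$ and $\zeta$ were everywhere dependent, we would get $\eta=c\zeta$ with $c$ a regular function on $\mathbf G\times\mathbf G$. This function is invariant under $x\mapsto xb^+$ and $y\mapsto b^-y$ for $b^\pm\in\mathbf B^\pm$, so it is constant. Then $ey(\xi_\alpha-ce)xe=0$ for all $x,y$. Irreducibility gives $\xi_\alpha=ce$, contrary to the hypothesis.

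We can therefore choose $x,y\in G^+$ near $1$ with $\eta,\zeta$ independent and $\zeta\in L^+$. Lemma 6 gives an elliptic $l\in L^+$ with $\eta\zeta^{-1}l$ proximal. Replace $x$ by $xm$, where $m\in\mathbf M(F)\cap G^+$ and $\pi(m)=\zeta^{-1}l$. Now $\eta$ is proximal and $\zeta$ is elliptic. After a small perturbation of $(x,y)$, condition (2) also holds for every $\beta\ne\alpha$.

The matrix $\xi_\alpha xey$ has the same nonzero eigenvalues as $\eta$, with multiplicities. So $\xi x\varepsilon y$ is proximal. Moreover $e(xey)e=\pi(x)\pi(y)$ is conjugate to $\zeta$, hence elliptic. By Lemma 2 we can take $k\in\Gamma$ close to $x\varepsilon y$ in $\mathbb P$. ∎

**Proposition 8.** *For every neighborhood $O$ of $e$, there is a definable set $P\subset\Gamma\cap O$ containing all elements of $\Gamma$ sufficiently close to $e$.*

*Proof.* By Lemma 7 and compactness, there are finitely many $k_i\in\Gamma^\circ$, with $\pi(k_i)$ elliptic, such that for each $g\in\Gamma\setminus O$ some $gk_i$ is proximal. Put
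$$P=\{g\in\Gamma:gk_i\notin X\text{ for all }i\},$$
and apply Lemmas 1 and 5. ∎

### 4.3. Limits are first order

Fix a compact neighborhood $\Omega$ of $e$ on which $e\xi e$ is invertible on $V_0$. Then $\Omega'=e\Omega e\cap L$ is compact. By Proposition 8, we can choose open neighborhoods $O_0,O_1$ of $e$ and definable sets $P_0,P_1$ with
$$\Gamma\cap O_i\subset P_i,\qquad\overline{P_0}\subset O_1,\qquad P_1\subset\Omega.$$

**Lemma 9.** *There is $n$ such that, for every identity neighborhood $O\subset L$, there is a tuple $\mathbf h=(h_i,h_i')_{i\le n}$ in $\Gamma^\circ$ with the following properties:*

1. *$h_ieh_i'$ and $\pi(h_i)\pi(h_i')$ lie in $O_0$ for all $i$;*
2. *if $l\in L$ and $\pi(h_i)l\pi(h_i')\in\Omega'$ for all $i$, then $l\in O$.*

*Proof.* For a conjugate $c$ of $b$, the elements $l$ with $\{c^Nlc^{-N}\}_{N\ge0}$ bounded form a proper parabolic subgroup. Choose $L$-conjugates $c_2,\dots,c_n$ of $b$ whose parabolics intersect trivially, and put $c_1=1$.

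Let $C$ be a compact neighborhood of $\Omega'$ in $L$. Any sequence $l_N\in\bigcap_ic_i^{-N}Cc_i^N$ is bounded. The matrix components of $l_N$ expanded by conjugation by $c_i$ tend to zero. So all its limit points lie in all the parabolics, and $l_N$ tends to the identity. Hence $\bigcap_ic_i^{-N}Cc_i^N\subset O$ for large $N$. Take $h_i,h_i'\in\Gamma$ close enough to $c_i^N,c_i^{-N}$. ∎

**Lemma 10.** *The quantifier "for all $t\in A$ sufficiently close to $e$" is first-order expressible, and $\Gamma^\circ$ is definable.*

*Proof.* Both claims are trivial if $e=1$, so assume $e\ne1$.

The function $\delta$ is bounded on $A\cap P_1$. Since $\overline A$ is compact, a finite union $D$ of $A$-translates of this set contains all $t\in A$ with $\delta(t)$ small. The sets $aD$, for $a\in A$, then form a base of the filter $\delta\to0$. So "for all $s\in A$ with $\delta(s)$ sufficiently small" is first order.

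For $\mathbf h\in\Gamma^{2n}$, let $N_{\mathbf h}$ be the set of $t\in A$ such that, for all $s\in A$ with $\delta(s)$ sufficiently small,
$$\bigwedge_i\bigl(h_ish_i'\in P_0\ \Rightarrow\ h_isth_i'\in P_1\bigr).$$

The compact set $\{\tau\in\overline A:h_i\tau h_i'\in\overline{P_0}\}$ lies in the open set $\{\tau\in\overline A:h_i\tau h_i'\in O_1\}$. It stays there after any sufficiently small translation. Every sequence with $\delta(s)\to0$ has a subsequence converging to a point of $\overline A$. It follows that $N_{\mathbf h}$ contains all $t$ with $\pi(t)$ close enough to $e$.

Conversely, choose $\mathbf h$ by Lemma 9 for a given $O$, and let $t\in N_{\mathbf h}$. Letting $s\to e$ gives $h_i\pi(t)h_i'\in\Omega$. Hence $\pi(h_i)\pi(t)\pi(h_i')\in\Omega'$ for all $i$, and $\pi(t)\in O$. So the uniformly definable sets $aD\cap N_{\mathbf h}$ form a base of the filter $t\to e$. This proves the first claim.

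Finally, $g\in\Gamma^\circ$ if and only if there are $s\in A$ and $g'\in\Gamma$ such that $sgtg'\in P_1$ for all $t\in A$ close to $e$. If $g\in\Gamma^\circ$, take $g'$ close to $\pi(g)^{-1}$ and then $s$ close to $e$. Conversely, the condition gives $sgeg'\in\Omega$. So $\pi(s)(ege)(eg'e)$ is invertible, and therefore so is $ege$. ∎

For a tuple $\mathbf g=(g_1,\dots,g_j)$ in $\Gamma^\circ$, write $\pi(\mathbf g)=\pi(g_1)\cdots\pi(g_j)$. Let $R_i(\mathbf g)$ be the formula saying that $tg_1tg_2\cdots tg_jt\in P_i$ for all $t\in A$ close to $e$. This product tends to $\pi(\mathbf g)$, so
$$\pi(\mathbf g)\in O_i\ \Rightarrow\ R_i(\mathbf g)\ \Rightarrow\ \pi(\mathbf g)\in\overline{P_i}.$$
For $\mathbf h\in(\Gamma^\circ)^{2n}$, define
$$\operatorname{Small}_{\mathbf h}(\mathbf g):\quad\bigwedge_i\bigl(R_0(h_i,h_i')\Rightarrow R_1(h_i,\mathbf g,h_i')\bigr).$$
The inclusion $\overline{P_0}\subset O_1$ and Lemma 9 give, respectively:

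- **(S1)** For every $\mathbf h$, $\operatorname{Small}_{\mathbf h}(\mathbf g)$ holds whenever $\pi(\mathbf g)$ is close enough to the identity.
- **(S2)** For every identity neighborhood $O\subset L$, there is $\mathbf h$ such that $\operatorname{Small}_{\mathbf h}(\mathbf g)$ implies $\pi(\mathbf g)\in O$.

## 5. Defining algebraic relations

Call a subset of $L^j$ *Diophantine* if it is a projection of the solution set of a finite system of group equations with constants in $L_0=L\cap\mathbf L(F_0)$.

**Lemma 11.** *If $Z\subset L^j$ is Diophantine, then the set of $(g_1,\dots,g_j)\in(\Gamma^\circ)^j$ with $(\pi(g_1),\dots,\pi(g_j))\in Z$ is definable in $\Gamma$.*

*Proof.* First suppose there are no constants. By adding unknowns for inverses, we may write the equations as $w(\mathbf x,\mathbf y)=1$ with each $w$ a positive word. Fix $\mathbf h_0$ as in (S2) for a compact $O$. Consider the formula
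$$\exists\mathbf z\ \forall\mathbf h\ \exists\mathbf y\quad\bigwedge_\nu\operatorname{Small}_{\mathbf h_0}(z_\nu,y_\nu)\ \wedge\ \bigwedge_w\operatorname{Small}_{\mathbf h}(w(\mathbf g,\mathbf y)).\tag{7}$$
All variables range over $\Gamma^\circ$, and each word is read as the tuple of its letters.

If the system has a solution $\mathbf l$ in $L$, choose $\pi(z_\nu)$ near $l_\nu^{-1}$ and then, given $\mathbf h$, choose $\pi(y_\nu)$ near $l_\nu$. By (S1), formula (7) holds. Conversely, (7) and (S2) give arbitrarily good approximate solutions in one compact set. A limit point of these is a solution. Constants from $\pi(\Gamma^\circ)$ are handled by fixing some of the $g_i$.

Now take arbitrary constants in $L_0$. Choose $p_1,\dots,p_k\in\pi(\Gamma^\circ)$ generating a Zariski dense subgroup of $\mathbf L$. Choose a number field $K'\subset F_0$ and a finite set of places $S'$ such that $\Delta=L\cap\mathbf L(\mathcal O_{K',S'})$ has higher rank and contains the constants and the $p_i$. Take a finite presentation of $\Delta$ whose generating tuple $\mathbf c$ includes these elements.

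By Margulis superrigidity [M, Ch. VIII, Theorem C], a homomorphism $\Delta\to\mathbf L(F)$ with Zariski dense image is induced by a field embedding $\sigma:K'\to F$ and an isomorphism ${}^\sigma\mathbf L\to\mathbf L$. If it fixes every $p_i$, the isomorphism is determined by $\sigma$. So the relations of $\Delta$, with the $p_i$ held fixed, have finitely many solutions in $L$. In particular, $\mathbf c$ is an isolated solution.

Introduce unknowns for the entries of $\mathbf c$, use them in place of the constants, and add these equations. In (7), take $O$ small, and fix the corresponding $z_\nu$ as parameters with $\pi(z_\nu)$ very near $c_\nu^{-1}$. This confines the new unknowns to a neighborhood of $\mathbf c$ containing no other solution. The first argument now applies. ∎

The next lemma places the field on a root subgroup, following Malcev's method as used in [BMP].

**Lemma 12.** *Every polynomial equation over $F_0$ in the entries of $\operatorname{Ad}l_1,\dots,\operatorname{Ad}l_j$ defines a Diophantine subset of $L^j$.*

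*Proof.* View $\mathbf L$ in its adjoint representation on $\mathfrak l$, of dimension $d$. Let $\mathbf Z$ be the centralizer of the split torus $\pi(\mathbf S)$. The highest weight space of this torus in $\mathfrak l$ is absolutely irreducible under $\mathbf Z$. So the center of $\mathbf Z$ acts on it by a character $\chi$. Choose a nonzero $F_0$-rational vector $N$ in this space, and put $u(x)=\exp(x\operatorname{ad}N)\in L$ for $x\in F$.

The group $C=L\cap Z(\mathbf Z)$ is the centralizer of finitely many elements of $L_0\cap\mathbf Z$, so it is Diophantine. Its image $\chi(C)$ is open and of finite index in $F^\times$. Every $x\in F$ is a difference of two elements of $\chi(C)$, since $x=y(1+x/y)-y$ with $y\in\chi(C)$ large. If $x=\chi(c)-\chi(c')$, then
$$u(xz)=cu(z)c^{-1}\,c'u(z)^{-1}c'^{-1}\qquad(z\in F).$$
Taking $z=1$ shows that $u(F)$ is Diophantine. Using the same $c,c'$ for $1$ and for $z$ defines multiplication on $u(F)$, and addition is the group law. So polynomial equations over $F_0$ in the parameters of $u$ are Diophantine conditions.

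Choose $q_1,\dots,q_d\in L_0$ such that the vectors $N_i=\operatorname{Ad}(q_i)N$ form a basis of $\mathfrak l$. Put $u_i(x)=q_iu(x)q_i^{-1}$ and $\psi(\mathbf x)=u_1(x_1)\cdots u_d(x_d)$. By the inverse function theorem, $\psi(F^d)$ contains an identity neighborhood.

Put $Y_j=\sum_iz_{ij}\operatorname{ad}N_i$. Then $(z_{ij})$ is the matrix of $\operatorname{Ad}l$ in our basis if and only if there are $\epsilon,\epsilon'\in F$ and $\mathbf x_1,\dots,\mathbf x_d\in F^d$ such that, for all $j$,
$$l\,u_j(\epsilon)\,l^{-1}=\psi(\mathbf x_j),\qquad\epsilon\epsilon'=1,\qquad Y_j^d=0,\qquad\psi(\mathbf x_j)=\sum_{k<d}\frac{\epsilon^kY_j^k}{k!}.$$
For necessity take $\epsilon$ small, and for sufficiency take logarithms. The first condition is a group equation, and the others are polynomial equations in the parameters. So the maps $l\mapsto u(z_{ij})$ have Diophantine graphs, which proves the lemma. ∎

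**Proposition 13.** *For every $K$-constructible set $Z\subset\mathbf G^j$, the set $Z\cap\Gamma^j$ is definable in the group $\Gamma$.*

*Proof.* For $f,f'\in\Gamma$, consider the pairs $(g,g')\in\mathbf G^2$ such that $\pi(fgf')$ and $\pi(fg'f')$ are equal or one of them is undefined. They form a Zariski closed set.

The intersection of all these sets is the diagonal. Indeed, if $(g,g')$ lies in it, then by Zariski density $z=g^{-1}g'$ satisfies $\pi(xzy)=\pi(xy)$ as rational maps in $(x,y)$. The elements $z$ with this property form a normal subgroup of the simple group $\mathbf G(\overline F)$. It is proper because $\pi$ is not constant, so $z=1$.

By Noetherianity, finitely many pairs $(f_i,f_i')$ suffice. Writing $*$ for an undefined value, we obtain an injective $F_0$-constructible map
$$\mathbf G\to(\mathbf L\sqcup\{*\})^m,\qquad g\mapsto(\pi(f_igf_i'))_i.$$
By Chevalley's theorem, the image of $Z$ is $F_0$-constructible. So membership in $Z$ is a Boolean combination of conditions $f_ig_\nu f_i'\in\Gamma^\circ$ and of polynomial equations over $F_0$ in the $\pi(f_ig_\nu f_i')$. These are definable by Lemmas 10–12. ∎

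## 6. Proof of Theorem B

We first code $\mathbf G(K)$ through its action as the commensurator of $\Gamma$. Choose $x_1,\dots,x_n$ in a neat finite-index subgroup of $\Gamma$, with trivial common centralizer in $\mathbf G$. By neatness, each $\langle x_i\rangle$ has connected Zariski closure. So $x_1^m,\dots,x_n^m$ also have trivial common centralizer, for every $m\ge1$.

Let $D\subset\mathbf G^{2n}$ be the set of pairs of tuples $(\mathbf y,\mathbf y')$ for which exactly one $q\in\mathbf G(\overline K)$ satisfies $q\mathbf yq^{-1}=\mathbf y'$. The set $D$ and the map $q:D\to\mathbf G$ are $K$-constructible. By uniqueness, $q$ sends $D\cap\Gamma^{2n}$ into $\mathbf G(K)$. This map is onto, because every element of $\mathbf G(K)$ commensurates $\Gamma$ and so conjugates some tuple $(x_i^m)_i$ into $\Gamma^n$.

The variety $\mathbf G$ is $K$-unirational. By Lüroth's theorem, it contains a curve $K$-birational to the line. So there is a $K$-constructible function $\varphi:\mathbf G\to\mathbb A^1$ with $\varphi(\mathbf G(K))$ cofinite in $K$. After changing $\varphi$ at finitely many points off the curve, we have $\varphi(\mathbf G(K))=K$.

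Thus $\varphi\circ q$ maps $D\cap\Gamma^{2n}$ onto $K$. By Proposition 13, its domain is definable, and so are the pullbacks of equality, addition and multiplication. So is the relation "$\varphi(q(d))$ is the $(i,j)$ entry of $g$". Hence $\Gamma$ interprets the field $K$, and the matrix entries $\Gamma\to K$ are definable functions.

By Julia Robinson's theorem [Ro], $\mathbb Z$ is definable in $K$. So $\Gamma$ interprets $\mathbb Z$. Conversely, a $\mathbb Q$-basis of $K$ lets us code matrices by tuples of integers. Since $\Gamma$ is finitely generated, the codes of its elements form a recursively enumerable set, and this interprets $\Gamma$ in $\mathbb Z$.

The resulting copy of $\Gamma$ inside $\Gamma$ is definably isomorphic to $\Gamma$, because the matrix entries are definable. The resulting copy of $\mathbb Z$ inside $\mathbb Z$ is definably isomorphic to $\mathbb Z$, because the isomorphism is given by a recursion. This is a bi-interpretation. ∎
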